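\documentclass[11pt,reqno]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}

\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\RE}{\mathbb{R}}
\newcommand{\CX}{\mathbb{C}}
\newcommand{\ZE}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\we}{\wedge}
\newcommand{\hk}{\mathbin{\lrcorner}}
\newcommand{\minus}{\smallsetminus}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\renewcommand{\phi}{\varphi}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lemma}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thrm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thrm]{Remark}

\begin{document}

\title{Compact manifolds with holonomy $\Spin(7)$ and $G_2$\\ collapsing along circles}
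\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct compact 8-manifolds with holonomy $\Spin(7)$ which collapse along
circles to the quotient of a $G_2$-manifold by an involution, and compact
7-manifolds with holonomy $G_2$ which collapse to the quotient of a Calabi--Yau
3-fold by an antiholomorphic involution. The circle bundle is non-trivial and
degenerates over disjoint calibrated submanifolds, along which families of
Taub--NUT and Atiyah--Hitchin spaces bubble off. This establishes, for disjoint
branes, the lift of compact type IIA orientifolds to M-theory predicted in
physics. The proof uses a new existence theorem for torsion-free
$\Spin(7)$-structures, in which the injectivity radius is replaced by the volume
of an anisotropic cell.
\end{abstract}

The groups $G_2$ and $\Spin(7)$ are the exceptional entries in Berger's list of
Riemannian holonomy groups. They occur in dimensions 7 and 8 and the corresponding
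metrics are Ricci-flat. The first compact examples were obtained by Joyce
\cite{joyce} by resolving orbifold singularities, and more general resolution
theorems are due to Joyce and Karigiannis \cite{JK} and Majewski \cite{majewski}.
A second method, due to Kovalev \cite{tcs}, joins two asymptotically cylindrical
manifolds along their ends. Asymptotically cylindrical manifolds with holonomy
$\Spin(7)$ were constructed in \cite{acyl}, by extending Joyce's existence theorem
for torsion-free structures.

A third method has long been suggested by the duality between M-theory and type
IIA string theory \cite{sen,KM}. One starts in one dimension less, with a
Calabi--Yau 3-fold or a $G_2$-manifold and an involution, and takes a circle
bundle with very short fibres. The bundle is singular along the fixed set
(the O6-planes) and along further calibrated submanifolds (the D6-branes). It
should be completed there by Atiyah--Hitchin and Taub--NUT spaces, respectively.
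Foscolo \cite{foscolo-k3} proved the 4-dimensional version of this prediction, for
K3 surfaces collapsing to $T^3/\ZE_2$. Complete \emph{non-compact} metrics with
exceptional holonomy on circle bundles were constructed by Foscolo, Haskins and
Nordstr\"om \cite{FHN} and Foscolo \cite{foscolo-spin7}. To our knowledge the
compact case has remained open. One can shorten a circle in an orbifold and then
resolve on a much smaller scale, but the circle bundle is then flat and only ALE
spaces appear.

In this paper we carry out the compact construction in both dimensions. Let $Y$ be
a compact $G_2$-manifold with an involution $\sigma$ which reverses the 3-form and
fixes a coassociative submanifold $\Sigma$. Let $D$ be a $\sigma$-invariant
coassociative submanifold disjoint from $\Sigma$, and let $P$ be a circle bundle
on the complement with degree 1 around $D$ and degree $-4$ around $\Sigma$; in
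particular $[D]=4[\Sigma]$. Under the cohomological conditions of
Definition~\ref{config} we prove that $P/\sigma$ can be completed to a closed
8-manifold with torsion-free $\Spin(7)$-structures collapsing to $Y/\sigma$
(Theorem~\ref{main}). Taking $Y=X\times S^1$ gives $G_2$-manifolds collapsing to
a quotient of a Calabi--Yau 3-fold $X$ (Theorem~\ref{main.g2}). We give examples
in which both the collapsing manifold and the base have full holonomy:
$\Spin(7)$ over $G_2$, and $G_2$ over $SU(3)$.

The main obstacle is analytic. If the circles have length of order $\eps$, then
Joyce's theorem \cite[Theorem~13.6.1]{joyce}, like its extension in \cite{acyl},
asks for an approximate solution with $L^2$ error of order $\eps^{13/3}$. This is
far beyond what the linearised equations provide. We replace it by
Theorem~\ref{exist}, which here asks only for an error $o(\eps^2)$. The point is
that the Lie derivative of a closed form is exact, and an exact 4-form has
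self-dual and anti-self-dual parts of equal $L^2$ norm. Joyce's $L^2$ estimate can
therefore be differentiated along any vector field which distorts the structure by
a bounded amount. Along the branes such fields may have length 1 rather than
$\eps$. No spectral gap or Liouville theorem is needed. Commuting an equation with
vector fields is of course a classical device; other improvements of Joyce's
estimates, for orbifold resolutions and in weighted H\"older spaces, are in
\cite{platt,majewski}. The use of Green's operator to attach a circle bundle to a
calibrated cycle goes back to Hitchin \cite{hitchin}, see also \cite{SZ}, and the
linearised equations are those of \cite{FHN,foscolo-spin7}.

We recall background material in \S\ref{synopsis} and prove the existence theorem
in \S\ref{existence}. The Taub--NUT and Atiyah--Hitchin spaces are described in
\S\ref{alf}. In \S\ref{orientifolds} we state the main theorems and solve the
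problem approximately away from the branes. The construction is completed in
\S\ref{gluing}, and \S\ref{examples} contains the examples.

Intersecting branes are not treated. Unlike the resolution theorem of \cite{JK},
our theorems do not assume a nowhere vanishing harmonic form on the fixed set.
Such forms do exist in the examples of \S\ref{examples}, however, and there it is
the metrics and their degeneration that are new; we do not claim new diffeomorphism
types.

\section{$\Spin(7)$-structures and $G_2$-structures}\label{synopsis}

The facts in this section can be found in \cite[Chap.~10]{joyce}. Throughout,
$(i,j,l)$ is a cyclic permutation of $(1,2,3)$. On $\RE^3_x\oplus\RE^4_y$ put
$\alpha_1=dy_{12}+dy_{34}$, $\alpha_2=dy_{13}-dy_{24}$,
$\alpha_3=-dy_{14}-dy_{23}$ and
\begin{equation}\label{std}
\phi_0=dx_{123}+\sum dx_i\we\alpha_i,\qquad
*\phi_0=dy_{1234}+\sum dx_{jl}\we\alpha_i .
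\end{equation}
The Cayley form on $\RE\oplus\RE^7$ is
\begin{equation}\label{cayley}
\Phi_0=dx_0\we\phi_0+*\phi_0=dy_{1234}+dx_{0123}+\sum(dx_{0i}+dx_{jl})\we\alpha_i .
\end{equation}

A 4-form $\Phi$ on an oriented 8-manifold is \emph{admissible}, or a
$\Spin(7)$-structure, if it equals $\Phi_0$ in some oriented frame at each point.
It determines a metric $g(\Phi)$, whose holonomy lies in $\Spin(7)$ when
$d\Phi=0$; then $\Phi$ is \emph{torsion-free}. There is a smooth
$GL_+(8,\RE)$-equivariant retraction $\Theta$ of a neighbourhood of the admissible
forms onto the admissible forms, and $D\Theta_\Phi(\eta)=\eta$ for $\eta$
anti-self-dual. If a compact simply-connected manifold has a torsion-free
$\Spin(7)$-structure, then either its holonomy is $\Spin(7)$ or the subbundle
$\Lambda^2_7$ has a non-zero parallel section.

A $G_2$-structure $\phi$ on a 7-manifold is a 3-form modelled on $\phi_0$. We write
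$\psi=*_\phi\phi$, and call $(Y,\phi)$ a \emph{$G_2$-manifold} if $d\phi=d\psi=0$.
A compact $G_2$-manifold has holonomy $G_2$ exactly when $\pi_1$ is finite. The
projections $\pi_d$ in $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{14}$ and
$\Lambda^3=\Lambda^3_1\oplus\Lambda^3_7\oplus\Lambda^3_{27}$, and the wedge product
with $\phi$, commute with the Laplacian. We have
\begin{equation}\label{g2id}
\alpha\we\phi=*(2\pi_7\alpha-\pi_{14}\alpha)\quad(\alpha\in\Lambda^2),\qquad
*(v\hk\phi)=v^\flat\we\psi,\qquad |v\hk\phi|^2=3|v|^2 .
\end{equation}
The derivative of the map $\phi\mapsto *_\phi\phi$ is
$*(\frac43\pi_1+\pi_7-\pi_{27})$. If $\theta$ is a connection on a circle bundle
over a 7-manifold, $\hat\phi$ is a $G_2$-structure and $H>0$ is a function, then
\begin{equation}\label{circle}
\eps\theta\we\hat\phi+H^{2/3}*_{\hat\phi}\hat\phi
\end{equation}
is admissible, with metric $H^{-1}\eps^2\theta^2+H^{1/3}g(\hat\phi)$.

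A 4-dimensional submanifold $N\subset Y$ is \emph{coassociative} if $\phi|_N=0$.
It is oriented by $\psi$, and its normal bundle $\nu$ by $\phi$. An oriented
orthonormal frame $e_i$ of $\nu$ gives a frame $\alpha_i=(e_i\hk\phi)|_N$ of
$\Lambda^2_+N$ in which \eqref{std} holds along $N$. Thus $\nu\cong\Lambda^2_+N$.

\section{Existence of torsion-free $\Spin(7)$-structures}\label{existence}

Let $V_1,\ldots,V_m$ be vector fields on a compact 8-manifold with a
$\Spin(7)$-structure $\Phi$. For a word $I=(i_1,\ldots,i_p)$ let
$\Lie_I=\Lie_{V_{i_1}}\cdots\Lie_{V_{i_p}}$ be the iterated Lie derivative, and
put $|I|=p$. Using the metric $g(\Phi)$, define
$$
\|u\|_n^2=\sum_{|I|\le n}\int|\Lie_Iu|^2\vol .
$$
No bound on the lengths of the $V_a$ is assumed.

\begin{thrm}\label{exist}
For each $m$ and $A$ there are $c,C>0$ with the following property. Let $\Phi$ be a
$\Spin(7)$-structure on a closed 8-manifold $M$ and let $e$ be a 4-form with
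$d(\Phi+e)=0$. Suppose that $V_1,\ldots,V_m$ span each tangent space and that, for
some $v>0$,
\begin{enumerate}\itemsep0em
\item[(a)] $|\Lie_I\Phi|\le A$ for $|I|\le16$;
\item[(b)] $v\,\sup|f|\le\sum_{|I|\le8}\int|\Lie_If|\vol$ for all smooth
functions $f$;
\item[(c)] $\|e\|_{16}\le c\,v^{1/2}$.
\end{enumerate}
Then $M$ has a smooth torsion-free $\Spin(7)$-structure $\tilde\Phi$ with
$\sup|\tilde\Phi-\Phi|\le Cv^{-1/2}\|e\|_{16}$. Every diffeomorphism preserving
$\Phi$ and $e$ preserves $\tilde\Phi$.
\end{thrm}

\begin{proof}
All constants below depend only on $m$ and $A$. A smooth $GL_+(8,\RE)$-equivariant
function of tensors commutes with pull-back by flows, so its Lie derivatives are
given by the chain rule. The derivatives of such a function are again equivariant,
so the rule can be iterated. The coefficients are bounded by evaluating them in a
frame where $\Phi=\Phi_0$. In particular, by (a), the tensors $\Lie_Ig(\Phi)$ and
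$\Lie_I*$ are bounded for $|I|\le16$. Applying (b) to $f=|\Lie_Iu|^2$ gives, for
every 4-form $u$,
\begin{equation}\label{sob}
\sup|\Lie_Iu|\le Cv^{-1/2}\|u\|_{16},\qquad |I|\le8 .
\end{equation}

For a 4-form $f$ let $f_c$ be the coexact part in its Hodge decomposition and put
$Tf=f_c-*f_c$. Then $Tf$ is anti-self-dual, $Tf-f$ is closed, and
$\|Tf\|_0\le\sqrt2\|f\|_0$. We claim that
\begin{equation}\label{linear}
\|Tf\|_{16}\le C\|f\|_{16}.
\end{equation}
Put $\eta=Tf$ and let $|I|\ge1$. By Cartan's formula $\xi=\Lie_I(\eta-f)$ is exact.
Hence $\int\xi\we\xi=0$, that is, $\|\xi\|_0=\sqrt2\|\xi^+\|_0$, where $\xi^+$ is
the self-dual part. Applying $\Lie_I$ to $(1+*)\eta=0$ expresses $(\Lie_I\eta)^+$
as a sum of terms $(\Lie_J*)\Lie_{J'}\eta$ with $|J'|<|I|$. Therefore
$$
\|\Lie_I\eta\|_0\le C\bigl(\|\Lie_If\|_0+\|\eta\|_{|I|-1}\bigr),
$$
and \eqref{linear} follows by induction.

Let $\NN(a,b)=\Theta(a+b)-\Theta(a)-D\Theta_a(b)$. This is smooth and equivariant,
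and vanishes to second order at $b=0$. For anti-self-dual $\eta$ we have
$\Theta(\Phi+\eta)=\Phi+\eta+\NN(\Phi,\eta)$. With $\eta_s=\eta'+s(\eta-\eta')$,
$$
\NN(\Phi,\eta)-\NN(\Phi,\eta')
=\int_0^1\!\!\int_0^1D_b^2\NN(\Phi,t\eta_s)(\eta_s,\eta-\eta')\,dt\,ds .
$$
Suppose that $v^{-1/2}\|\eta\|_{16}$ and $v^{-1/2}\|\eta'\|_{16}$ are small, and
apply $\Lie_I$ with $|I|\le16$. Each resulting term is a bounded coefficient times
one derivative of $\eta-\eta'$ and one or more derivatives of $\eta_s$. At most one
of these factors has order greater than 8. Estimate a factor of highest order in
$L^2$ and the others by \eqref{sob}. This gives
\begin{equation}\label{quad}
\|\NN(\Phi,\eta)-\NN(\Phi,\eta')\|_{16}\le
Cv^{-1/2}\bigl(\|\eta\|_{16}+\|\eta'\|_{16}\bigr)\|\eta-\eta'\|_{16}.
\end{equation}

If $c$ is small, then by \eqref{linear} and \eqref{quad} the map
$\eta\mapsto T(e-\NN(\Phi,\eta))$ is a contraction on a ball of radius
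$C\|e\|_{16}$ in the anti-self-dual forms. Since the $V_a$ span, $\|\cdot\|_{16}$
is a Sobolev norm, and the iterates of $0$ converge to a fixed point $\eta$ of
class $C^8$. It satisfies
\begin{equation}\label{eqn}
d\bigl(\eta+\NN(\Phi,\eta)\bigr)=de .
\end{equation}
Hence the admissible form $\tilde\Phi=\Theta(\Phi+\eta)$ is closed, and \eqref{sob}
gives the stated bound. The symbol of $d$ on anti-self-dual forms is injective and
$|\eta|$ is small. So \eqref{eqn} is an overdetermined elliptic system, and $\eta$
is smooth by interior $L^p$ estimates, as in \cite[\S13.7]{joyce}. Finally, the
iteration depends only on $\Phi$ and $e$, which proves the last claim.
\end{proof}

\begin{rmk}\label{regularity}
The same interior estimates apply uniformly in families. Suppose that on a ball,
possibly after rescaling or passing to a local covering, $\Phi$ converges smoothly
to a $\Spin(7)$-structure and $e\to0$ smoothly. If $v^{-1/2}\|e\|_{16}\to0$, then
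$\tilde\Phi-\Phi\to0$ smoothly on smaller balls.
\end{rmk}

\section{Taub--NUT and Atiyah--Hitchin spaces}\label{alf}

On $\RE^3\minus0$ put $r=|x|$ and $\varsigma=\sum x_i\,dx_{jl}$. For
$k\in\{1,-2,-4\}$ let $H_k$ be the circle bundle of degree $k$, with its
homogeneous connection $\theta_k$ of curvature $\frac k2r^{-3}\varsigma$. The
bundle $H_1$ is the Hopf fibration of $\CX^2\minus0$, with symmetry group $G=U(2)$.
The bundle $H_{-2}$ consists of the unit tangent vectors to the spheres
$r=\mathrm{const}$, suitably oriented, and $H_{-4}$ is its square. These two have
symmetry group $G=SO(3)$. The derivative of $x\mapsto-x$ induces a free involution
on each of them, which commutes with $G$ and reverses $\theta_k$.

Where $h=1+k/2r$ is positive, the Gibbons--Hawking forms
$\omega^k_i=\theta_k\we dx_i+h\,dx_{jl}$ are a hyperk\"ahler triple. Direct
differentiation shows that $\omega_i^k$ and the volume form
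$h\,\theta_k\we dx_{123}$ have the primitives
\begin{equation}\label{prim}
\lambda^k_i=-x_i\theta_k+\tfrac12\Bigl(1+\frac kr\Bigr)(x_j\,dx_l-x_l\,dx_j),\qquad
\mu^k=-\theta_k\we\Bigl(\frac13+\frac k{4r}\Bigr)\varsigma .
\end{equation}

We use the following known facts \cite{AH,GM}, see also \cite[\S3]{foscolo-k3}.
There is a complete hyperk\"ahler 4-manifold $(Z_k,\omega_1,\omega_2,\omega_3)$
with an isometric action of $G$, which rotates the $\omega_i$ as it does the $x_i$.
Its end is equivariantly identified with the end $r\gg1$ of $H_k$, divided by the
involution when $k<0$, and $\omega_i-\omega^k_i$ decays exponentially with all
derivatives. The space $Z_1\cong\RE^4$ is Taub--NUT space. The Atiyah--Hitchin
space $Z_{-4}$ retracts onto $\RE P^2$, and $Z_{-2}$ is its double cover, rescaled.
For $k<0$, some loop in the end that projects to the generator of
$\pi_1(\RE P^2)$ is contractible in $Z_k$.

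\begin{lemma}\label{primitives}
There are an equivariant triple of 1-forms $\lambda_i$ and an invariant 3-form
$\mu_Z$ on $Z_k$ with $d\lambda_i=\omega_i$ and $d\mu_Z=\vol_Z$. They can be chosen
so that, for some constant $c_k$, the forms $\lambda_i-\lambda^k_i$ and
$\mu_Z-\mu^k-c_k\,\theta_k\we r^{-3}\varsigma$ decay exponentially with all
derivatives.
\end{lemma}

\begin{proof}
The connected group $G$ acts trivially on cohomology, so $[\omega_i]=0$; also
$H^4(Z_k)=0$. Averaging gives equivariant primitives on $Z_k$. On the end, radial
integration from infinity gives primitives exponentially close to \eqref{prim}.
The two choices differ by closed forms. The end has the real cohomology of $S^3$,
generated in degree 3 by $\theta_k\we r^{-3}\varsigma$. So up to a multiple of this
form the differences are exact, and we correct the global primitives by cutting off
equivariant potentials.
\end{proof}

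Let $N$ be a compact coassociative submanifold with normal bundle $\pi:\nu\to N$.
Let $Q\to N$ be a principal $G$-bundle lifting the frame bundle of $\nu$, with a
connection lifting the Levi-Civita connection of $\nu\cong\Lambda^2_+N$. Put
$$
\ZZ=Q\times_GZ_k,\qquad P^0=Q\times_GH_k .
$$
Forms on the fibres extend to these bundles as vertical forms, that is, they vanish
on horizontal vectors. The exterior derivative of an invariant form is then its
fibre derivative plus a \emph{curvature term}, in which the curvature of $Q$,
regarded as a 2-form with values in vertical vector fields, is contracted into the
form. The same holds for $\sum\gamma_i\we\alpha_i$ when $(\gamma_i)$ is an
equivariant triple.

In this way $\theta_k$ gives a connection $\theta^0$ on $P^0\to\nu\minus N$. The
$dx_i$ give vertical forms $\xi_i$ on $\nu$, and we have the global forms
$$
\tau=\sum x_i\alpha_i,\qquad \varsigma=\sum x_i\,\xi_{jl},\qquad
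\varpi=\sum(x_j\xi_l-x_l\xi_j)\we\alpha_i,\qquad \kappa^0=\frac{k}{4r}\varsigma .
$$
For $\eps>0$ we identify the end of $\ZZ$ with a part of $P^0$, or of its quotient,
by the dilation $x\mapsto\eps x$. Then
$\eps^2\sum\lambda_i^k\we\alpha_i+\eps^4\mu^k$ becomes
\begin{equation}\label{Lambda0}
\Lambda^0=-\eps\theta^0\we\bigl(\tau+\tfrac13\varsigma+\eps\kappa^0\bigr)
+\tfrac12\Bigl(1+\frac{\eps k}r\Bigr)\varpi .
\end{equation}

\section{A class of circle bundles over $G_2$-manifolds}\label{orientifolds}

Let $(Y,\phi)$ be a compact connected $G_2$-manifold and $\sigma$ an involution with
$\sigma^*\phi=-\phi$. Then $\sigma$ is an orientation-reversing isometry, and each
component of its fixed set $\Sigma$ is coassociative or an isolated point. Write
$H^2(Y)^-$ for the $(-1)$-eigenspace of $\sigma^*$ on real cohomology.

Given a compact coassociative submanifold $N$ and a locally constant function $k$
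on it, define a current $\delta$ of degree 3 by
$\int_Y\delta\we\beta=\int_Nk\beta$. With $\Gamma$ the Green's operator of the
Hodge Laplacian, put
\begin{equation}\label{KF}
K=2\pi\,\Gamma\delta,\qquad F=d^*K .
\end{equation}
These are smooth on $Y^*=Y\minus N$. If $\delta$ is exact, then $K$ is exact and
$dF=2\pi\delta$.

\begin{defi}\label{config}
We call $(Y,\phi,\sigma,D,P)$ an \emph{admissible configuration} if the following
hold.

(i) $\Sigma$ is non-empty and has no isolated points, and
$D=D_+\sqcup\sigma(D_+)$ is a compact coassociative submanifold. Put
$N=\Sigma\sqcup D$.

(ii) $P$ is a principal circle bundle over $Y^*$, with an involution that lifts
$\sigma$ and inverts the circle action. Its degree $k$ on the small spheres linking
$N$ is $1$ along $D$, and is $-4$ or $-2$ along each component of $\Sigma$. Near
each component of $\Sigma$, the bundle $P$ with its involution is isomorphic
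to $P^0$.

(iii) Connections on $P$ have curvature in the class $[F]\in H^2(Y^*)$.

(iv) No class in $H^2(Y)^-$ restricts to a non-zero anti-self-dual class on $D$.
\end{defi}

By the Gysin sequence, (ii) implies that $\delta$ is exact, so (iii) makes sense.
The two classes compared in (iii) differ by an element of $H^2(Y)^-$. Thus (iii) and
(iv) are automatic when $H^2(Y)^-=0$. Condition (iii) is a form of Hitchin's linear
equivalence of calibrated cycles \cite{hitchin}.

Near $D_+$, too, $P$ is isomorphic to $P^0$ for a suitable $Q$. Indeed,
$\Lambda^2_+D_+$ has a $U(2)$-structure because $D_+$ is spin$^c$. Two circle
bundles of degree 1 differ by a pull-back from $D_+$, and this can be absorbed
into $Q$. We may therefore fill in $P/\sigma$ by attaching $\ZZ$ over each component
of $\Sigma\sqcup D_+$. Let $M$ be the resulting closed 8-manifold.

\begin{thrm}\label{main}
Let $(Y,\phi,\sigma,D,P)$ be an admissible configuration. For all small $\eps>0$
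there is a torsion-free $\Spin(7)$-structure $\Phi_\eps$ on $M$, with the following
properties as $\eps\to0$.
\begin{enumerate}\itemsep0em
\item[(a)] $(M,g(\Phi_\eps))$ converges to $Y/\sigma$ in the Gromov--Hausdorff sense.
\item[(b)] For a connection $\theta$ with curvature $F$, the form
$\Phi_\eps-(\eps\theta\we\phi+\psi)$ tends to zero with all derivatives over compact
subsets of $Y^*$, measured in $\eps^2\theta^2+g(\phi)$. In particular the curvature
stays bounded there.
\item[(c)] Based at a fixed point of $\ZZ$, the metrics $\eps^{-2}g(\Phi_\eps)$
converge smoothly to $\RE^4\times Z_k$.
\end{enumerate}
Moreover $\pi_1(M)\cong\pi_1(Y/\sigma)$. If this group is trivial and $b^1(Y)=0$,
then $g(\Phi_\eps)$ has holonomy $\Spin(7)$ for all small $\eps$.
\end{thrm}

Let $(X,\omega,\Omega)$ be a compact Calabi--Yau 3-fold and $\sigma$ an involution
with $\sigma^*\omega=-\omega$ and $\sigma^*\Omega=\bar\Omega$. Then
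$\phi=ds\we\omega+\Im\Omega$ on $X\times S^1$ is reversed by $\sigma$, and
$L\times S^1$ is coassociative when $L$ is special Lagrangian, calibrated by
$\Re\Omega$.

\begin{thrm}\label{main.g2}
Suppose that $b^1(X)=0$. Let $L=L_+\sqcup\sigma(L_+)$ be a compact special
Lagrangian submanifold, and $P$ a circle bundle with involution over the complement
of $L$ and the fixed set. Suppose that their pull-backs to $X\times S^1$ satisfy
(i)--(iii) of Definition~\ref{config}. Then the closed 7-manifold $M^7$ obtained by
filling in $P/\sigma$ carries torsion-free $G_2$-structures collapsing to
$X/\sigma$, for which the analogues of (a)--(c) hold. We have
$\pi_1(M^7)\cong\pi_1(X/\sigma)$, and the holonomy is $G_2$ if this group is finite.
\end{thrm}

In the rest of this section we construct a closed, almost admissible 4-form on $P$.
We identify a tubular neighbourhood $U$ of $N$ with a neighbourhood of the zero
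section in $\nu$ by the exponential map, and shrink it when necessary. Put
$U^*=U\minus N$ and extend $r$ to a positive invariant function on $Y^*$. For a form
$\gamma$ on $Y^*$ or $U^*$ we write $\gamma=O(r^s)$ if, in coordinates $y$ along $N$
and $x$ normal to $N$, its coefficients satisfy
$$
|\partial_y^a\partial_x^b\gamma|\le C_{ab}\,r^{s-|b|}\qquad\text{for all }a,b .
$$
For $0<s<3$, the forms that are $O(r^{-s})$ are exactly the distributions conormal
to $N$ whose Fourier transform in $x$ is a symbol of order $s-3$.
Pseudodifferential operators act on conormal distributions by adding their order
\cite[\S18.2]{hormander}. Hence
\begin{equation}\label{mapping}
\Gamma\bigl(O(r^{-5/2})\bigr)=O(r^{-1/2}),\qquad
d^*\Gamma\bigl(O(r^{-3/2})\bigr)=O(r^{-1/2}).
\end{equation}

\begin{lemma}\label{poincare}
Let $\gamma=O(r^s)$ be a closed form on $U^*$, with $s>-1$ or $s=-\frac32$. Then
$\gamma=\pi^*\gamma_N+d\gamma'$, where $\gamma'=O(r^{s+1})$ and $\gamma_N$ is a
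smooth closed form on $N$. If $s>0$ then $\gamma_N=0$.
\end{lemma}

\begin{proof}
Let $m_t$ be multiplication by $t$ on $\nu$ and $E$ the Euler vector field. For
$s>-1$ the integral $\gamma'=\int_0^1m_t^*(E\hk\gamma)\,dt/t$ converges and is
$O(r^{s+1})$, and $\gamma-d\gamma'=\lim_{t\to0}m_t^*\gamma$. This limit is closed
and has no vertical components, so it is a pull-back from $N$. It vanishes if $s>0$.

For $s=-\frac32$ the form $\gamma$ is closed as a current on $U$, since
$r^{-3/2}r^2\to0$. Let $\beta$ be a cut-off function equal to 1 near $N$. By
\eqref{mapping}, $d^*\Gamma(\beta\gamma)=O(r^{-1/2})$. The difference
$\beta\gamma-dd^*\Gamma(\beta\gamma)$ is $d^*\Gamma d(\beta\gamma)$ plus a harmonic
form. It is therefore smooth and closed near $N$, and the first case applies to it.
\end{proof}

We shall also use that $\pi^*:H^p(N)\to H^p(U^*)$ is injective, since $\nu$ has odd
rank, and is an isomorphism for $p=1$.

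\begin{lemma}\label{monopole}
Put $u=\langle K,\phi\rangle$. Then $\pi_7K=0$ and
$d(u\psi-*K)=-F\we\phi$ on $Y^*$. Near $N$,
\begin{equation}\label{asympt}
\begin{gathered}
K=\frac k{2r}\xi_{123}+O(r^{-1/2}),\qquad F=\frac k{2r^3}\varsigma+O(r^{-3/2}),\\
u\psi-*K=\frac k{2r}\sum\xi_{jl}\we\alpha_i+O(r^{-1/2}).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
As $\phi|_N=0$ we have $\delta\we\phi=0$. Hence $\pi_7\delta=0$ and $\pi_7K=0$. Let
$v$ be a vector field with compact support in $Y^*$ and $e_a$ an orthonormal frame.
The forms $d(v\hk\phi)=\sum e^a\we(\nabla_av\hk\phi)$ and
$\sum\nabla_av^\flat\we(e_a\hk\phi)$ differ by the action of a skew endomorphism on
$\phi$, which lies in $\Lambda^3_7$. Therefore
\begin{align*}
\int\langle F,v\hk\phi\rangle
&=\int\sum\langle K,\nabla_av^\flat\we(e_a\hk\phi)\rangle
=-\int\sum\langle\nabla_aK,\;v_a\phi-e_a\hk(v^\flat\we\phi)\rangle\\
&=-\int du(v)+\int\langle dK,v^\flat\we\phi\rangle=-\int du(v).
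\end{align*}
Thus $\pi_7F=-\frac13\nabla u\hk\phi$, and \eqref{g2id} gives
$F\we\phi=3*\pi_7F-*F=-du\we\psi+d{*K}$.

Near $N$, the metric and the forms $\phi,\psi$ agree to within $O(r)$ with the
expressions \eqref{std} written in the coframe $\xi_i,dy_a$. If $K^0$ is a cut-off
of $\frac k{2r}\xi_{123}$, it follows that $\Delta K^0=2\pi\delta+O(r^{-2})$ as
currents. So $K-K^0=O(r^{-1/2})$ by \eqref{mapping}. The other two expansions follow.
\end{proof}

\begin{prop}\label{outer}
There are a connection $\theta$ on $P$ with curvature $F$, and forms
$\phi_1,\psi_1=O(r^{-1})$ and $\psi_2=O(r^{-2})$ on $Y^*$, such that
$$
\chi_\out=\eps\theta\we(\phi+\eps\phi_1)+\psi+\eps\psi_1+\eps^2\psi_2
$$
is closed and $\sigma$-invariant for every $\eps$, and the following hold.

(a) $\psi_1$ is the derivative at $\eps=0$ of
$(1+\eps u)^{2/3}*_{\phi+\eps\phi_1}(\phi+\eps\phi_1)$.

(b) Near each component of $\Sigma\sqcup D_+$ there is an identification
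$P\cong P^0$ for which $\theta-\theta^0=O(r^{-1/2})$ and
$$
\chi_\out=\pi^*v_\eps+d\Lambda_\out,\qquad
\Lambda_\out=\Lambda^0+\Lambda'+\eps\theta^0\we\Lambda'' .
$$
Here $v_\eps=\vol_N+\eps v_1+\eps^2v_2$ for smooth 4-forms $v_1,v_2$ on $N$, and
$\Lambda',\Lambda''$ are forms on $U^*$ which are $O(r^2+\eps r^{1/2})$, uniformly
on $r\ge\eps$. Near $\Sigma$ all this is compatible with $\sigma$.
\end{prop}

\begin{proof}
The forms $K$ and $F$ are anti-invariant under $\sigma$, and $u\psi-*K$ is
invariant. Each choice below is made compatible with $\sigma$, by averaging near
$\Sigma$ and by transport from $D_+$ to $\sigma(D_+)$. We use that curvature terms
are smaller by a factor $O(r)$ than the forms they arise from.

\emph{The connection.} By (iii) there is an anti-invariant connection $\theta$ with
curvature $F$. Under any identification $P\cong P^0$ we have
$d(\theta-\theta^0)=O(r^{-3/2})$, by \eqref{asympt}. Lemma~\ref{poincare} and the
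remark after it show that $\theta-\theta^0$ is the sum of an $O(r^{-1/2})$ form and
an exact form. A gauge transformation removes the latter.

\emph{The first order terms.} By \eqref{asympt}, $K-d\kappa^0$ is closed and
$O(r^{-1/2})$. So $K=\pi^*K_N+d(\kappa^0+O(r^{1/2}))$ on $U^*$. The 3-form $K_N$ is
exact because $K$ is, and it vanishes on $\Sigma$ by anti-invariance. On a closed
oriented 4-manifold every exact 3-form is the derivative of a self-dual form, so we
can choose a self-dual $\zeta$ on $D_+$ with $d\zeta=-K_N$. Let $w$ be a smooth
$\sigma$-invariant vector field on $Y$, supported near $D$, with
$(w\hk\phi)|_{D_+}=\zeta$. Put
$$
\phi_1=K+\Lie_w\phi,\qquad \psi_1=u\psi-*K+\Lie_w\psi .
$$
Then $\phi_1$ is exact and $d\psi_1=-F\we\phi$. Near $N$,
\begin{equation}\label{kappa}
\phi_1=d\kappa,\qquad \kappa=\kappa^0+O(r^{1/2}).
\end{equation}
Since $\pi_1K=\frac17u\phi$ and $\pi_7K=0$, the derivative of $*_\phi\phi$ in the
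direction $K$ is $\frac13u\psi-*K$. In the direction $\Lie_w\phi$ it is
$\Lie_w\psi$. This proves (a).

\emph{The second order term.} Let $\beta$ be an invariant cut-off function equal to
1 near $N$. The invariant closed 5-form $o=F\we\phi_1-d(\beta F\we\kappa)$ vanishes
near $N$. As $\varsigma\we\varsigma=0$, we have $F\we\kappa=O(r^{-3/2})$. Thus, for
every closed 2-form $\alpha$ on $Y$,
$$
\int_Y\alpha\we o=\int_Y\alpha\we F\we\phi_1 .
$$
This vanishes if $\alpha$ is invariant, since $\sigma$ reverses orientation. It also
vanishes if $\alpha|_N$ is exact, for then we may assume $\alpha=0$ near $N$ and use
that $\phi_1$ is exact. Anti-invariant forms restrict to zero on $\Sigma$. Hence
$[o]$ is determined by a linear functional on the image $A$ of $H^2(Y)^-$ in
$H^2(D_+)$.

We are free to add a harmonic self-dual form $\zeta'$ to $\zeta$. Since
$dF=2\pi\delta$, this changes the functional by
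$\alpha\mapsto-4\pi\int_{D_+}\alpha\we\zeta'$. By (iv), every functional on $A$ has
this form. So we may choose $\zeta$ with $[o]=0$, and write $o=-d\psi_2'$ with
$\psi_2'$ smooth on $Y$. Put $\psi_2=\psi_2'-\beta F\we\kappa$. Then
$d\psi_2=-F\we\phi_1$, and $\chi_\out$ is closed.

\emph{The primitive.} The closed forms $\phi-d(\tau+\frac13\varsigma)$ and
$\psi-\pi^*\vol_N-\frac12d\varpi$ are $O(r)$. By Lemma~\ref{poincare},
$$
\phi=d\mu,\quad \mu=\tau+\tfrac13\varsigma+O(r^2),\qquad
\psi=\pi^*\vol_N+d\bigl(\tfrac12\varpi+O(r^2)\bigr).
$$
Near $N$ we then have, by \eqref{kappa},
$$
\chi_\out=-\eps\,d\bigl(\theta\we(\mu+\eps\kappa)\bigr)+\psi
+\eps(\psi_1+F\we\mu)+\eps^2\psi_2' .
$$
Up to a curvature term,
$$
d\Bigl(\frac k{2r}\varpi\Bigr)
=\frac k{2r}\sum\xi_{jl}\we\alpha_i+\frac k{2r^3}\varsigma\we\tau .
$$
So by \eqref{asympt} the closed form $\psi_1+F\we\mu-d(\frac k{2r}\varpi)$ is
$O(r^{-1/2})$. The form $\psi_2'$ is smooth and closed near $N$. Applying
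Lemma~\ref{poincare} to both, we obtain $\chi_\out=\pi^*v_\eps+d\Lambda_\out$ with
$$
\Lambda_\out=-\eps\theta\we(\mu+\eps\kappa)
+\tfrac12\Bigl(1+\frac{\eps k}r\Bigr)\varpi+O(r^2+\eps r^{1/2}).
$$
For $r\ge\eps$ we have $\eps(\theta-\theta^0)\we(\mu+\eps\kappa)=O(\eps r^{1/2})$.
Comparison with \eqref{Lambda0} now gives (b).
\end{proof}

\section{The collapsing metrics}\label{gluing}

Fix $r_0$ so that Proposition~\ref{outer}(b) holds for $r\le r_0$. Let $R$ be a
smooth positive $G$-invariant function on $Z_k$, equal to $|x|$ on the end. Under
the identification by dilation in \S\ref{alf} we have $r=\eps R$, and we use this
formula to extend $r$ over $\ZZ$. We realise $M$ as the union of the \emph{tubes}
$\{r<r_0\}\subset\ZZ$ and the part $\{r>r_0/4\}$ of $P/\sigma$. The gluing will take
place at the radius
$$
\rho=\eps^{2/3}.
$$

On the tubes we have the metric $g_N+\eps^2g_Z$, defined using the connection on $Q$.
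On $P$ we have $\eps^2\theta^2+g(\phi)$. These are uniformly equivalent for
$\rho\le r\le r_0$, and we patch them to a reference metric $g_\eps$. From now on,
constants are independent of $\eps$.

We next choose the vector fields. Take finitely many vector fields $W_a$ which span
$TZ_k$, include generators of $G$, and on the end are invariant under dilations and
the circle action of $H_k$. Their lengths in $g_Z$ are bounded by $CR$. Let $\beta_0$
be a function of $r$, equal to 1 for $r\le r_0/2$ and supported in $r<r_0$. The
family $V_1,\ldots,V_m$ consists of the following fields, whose number does not
depend on $\eps$:
\begin{itemize}\itemsep0em
\item on each tube, $\beta_0$ times the horizontal lifts of finitely many vector
fields spanning $TN$;
\item on each tube, the vertical fields $\beta_0f_bW_a$, where $\{f_b\}$ is a
partition of unity on $N$ subordinate to local trivialisations of $Q$;
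\item finitely many fixed vector fields on $P$, invariant under $\sigma$ and the
circle, which are supported in $r>r_0/4$ and span the tangent spaces for
$r\ge r_0/2$.
\end{itemize}
For a form $\gamma$ on part of $M$, write $\gamma=\OO(f)$ if
$|\Lie_I\gamma|_{g_\eps}\le C_If$ for all $I$.

\begin{lemma}\label{fields}
(a) On $r\ge\rho$, a form which is $O(r^s)$ on $Y^*$ pulls back to one which is
$\OO(r^s)$. Also $\eps\theta=\OO(1)$ there, and $\eps\theta^0=\OO(1)$ on
$\rho\le r\le r_0$.

(b) Let $\gamma$ be a $p$-form on $Z_k$, each of whose iterated Lie derivatives along
the $W_a$ is bounded by a multiple of $R^s$. Then the vertical form $\eps^p\gamma$,
defined in a local trivialisation of $Q$, is $\OO(R^s)$ on $r\le r_0/4$.

(c) The inequality (b) of Theorem~\ref{exist} holds for $g_\eps$, with $v=c\,\eps^4$
for some $c>0$.
\end{lemma}

\begin{proof}
In a local trivialisation of $Q$ and for $r\le r_0/4$, each $V_a$ is a combination
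of the $\partial/\partial y_b$ and the $W_b$, with coefficients that are fixed smooth
functions of $y$. For $r\ge r_0/4$ each $V_a$ is a fixed circle-invariant field.

(a) On $r\ge\rho$ the $V_a$ are circle-invariant. They project to vector fields whose
components along $N$ are smooth and whose normal components are $O(r)$, and these
preserve the class $O(r^s)$. Also $\Lie_{V_a}\theta^0$ and $\Lie_{V_a}\theta$ are
pull-backs of $O(r^{-1})$ forms, and $\eps/r\le1$.

(b) We have $\Lie_{fW}\gamma=f\Lie_W\gamma+df\we(W\hk\gamma)$ for a function $f$ of
$y$. After multiplication by $\eps^p$, the second term has norm at most
$C\eps R\cdot R^s\le CR^s$, and it is of a form to which the same argument applies
again. The terms by which the vertical extension differs from the product extension
are of the same kind.

(c) Let $\hat g$ be a metric which on the tubes is $g_N$ plus a fixed $G$-invariant
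metric on $Z_k$ that is dilation-invariant on the end, and which is a fixed metric
on $\{r\ge r_0/2\}$. Then $(M,\hat g)$ has uniformly bounded geometry. The $V_a$ are
uniformly bounded with all derivatives and span uniformly with respect to $\hat g$.
The embedding $W^{8,1}\subset C^0$ on balls in $\RE^8$ gives the inequality for
$\vol(\hat g)$ with $v$ a constant. Finally, $\vol(g_\eps)/\vol(\hat g)$ is
comparable to $\eps^4R^3$ on the tubes and to $\eps$ outside them.
\end{proof}

\begin{prop}\label{esti}
For small $\eps$ there are a $\Spin(7)$-structure $\Phi=\OO(1)$ on $M$, with
$g(\Phi)$ uniformly equivalent to $g_\eps$, and a 4-form $e$ with $d(\Phi+e)=0$,
such that
$$
e=\OO(\eps^{2/3})\ \text{ on } r\le2\rho,\qquad
e=\OO(\eps^2r^{-2})\ \text{ on } r\ge2\rho .
$$
\end{prop}

\begin{proof}
By \eqref{circle} and \eqref{cayley}, the forms
\begin{align*}
\Phi_\out&=\eps\theta\we(\phi+\eps\phi_1)
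+(1+\eps u)^{2/3}*_{\phi+\eps\phi_1}(\phi+\eps\phi_1) &&(r\ge\rho),\\
\Phi_\inn&=\vol_N+\eps^4\vol_Z+\eps^2\sum\omega_i\we\alpha_i &&(r\le2\rho)
\end{align*}
are admissible. They are $\OO(1)$ by Lemma~\ref{fields}, and their metrics are
uniformly equivalent to $g_\eps$. By Proposition~\ref{outer}(a) and Taylor's theorem,
\begin{equation}\label{err.out}
\chi_\out=\Phi_\out+\OO(\eps^2r^{-2}).
\end{equation}

On each tube put $\Lambda_\inn=\eps^2\sum\lambda_i\we\alpha_i+\eps^4\mu_Z$ and
$\chi_\inn=\pi^*v_\eps+d\Lambda_\inn$. The forms $\eps^2\lambda_i$ and $\eps^4\mu_Z$
are $\OO(r)$ by \eqref{prim} and Lemma~\ref{primitives}, and the generators of $G$
have length at most $Cr$. So the curvature terms in $d\Lambda_\inn$ are $\OO(r^2)$,
and
\begin{equation}\label{err.in}
\chi_\inn=\Phi_\inn+\OO(\eps+r^2).
\end{equation}

On $\rho\le r\le2\rho$, Lemma~\ref{primitives} shows that $\Lambda_\inn-\Lambda^0$
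equals $c_k\eps^4\theta^0\we r^{-3}\varsigma$, up to a term which is exponentially
small in $\rho/\eps$ with all derivatives. Together with
Proposition~\ref{outer}(b), this gives
$\Lambda_\out-\Lambda_\inn=\Xi'+\eps\theta^0\we\Xi''$ up to such a term, where
$$
\Xi',\ \Xi''=O\bigl(r^2+\eps r^{1/2}+\eps^3r^{-2}\bigr)=O(\eps^{4/3}).
$$
Let $\beta$ be a fixed smooth function of $r/\rho$, equal to 0 for $r\le\rho$ and to
1 for $r\ge2\rho$. Since $\eps\,d\theta^0=O(\eps r^{-2})$ and $\eps\le r$, we get
\begin{equation}\label{err.neck}
d\bigl(\beta(\Lambda_\out-\Lambda_\inn)\bigr)=\OO(\eps^{4/3}/\rho)=\OO(\eps^{2/3}).
\end{equation}

Define $\chi=\chi_\inn+d(\beta(\Lambda_\out-\Lambda_\inn))$ on $r\le2\rho$ and
$\chi=\chi_\out$ on $r\ge2\rho$. This is a smooth closed form on $M$. Put
$\Phi=\Theta(\chi)$ and $e=\chi-\Phi$. The estimates follow from
\eqref{err.out}--\eqref{err.neck} and the chain rule for $\Theta$.
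\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The region $r\le2\rho$ has volume at most $C\eps\rho^3$. By Proposition~\ref{esti},
$$
\|e\|_{16}^2\le C\eps^{4/3}\cdot\eps\rho^3
+C\int_\rho^\infty\frac{\eps^4}{r^4}\,\eps r^2\,dr\le C\eps^{13/3}.
$$
With $v=c\,\eps^4$ from Lemma~\ref{fields}(c), this gives
$v^{-1/2}\|e\|_{16}\le C\eps^{1/6}$. For small $\eps$, Theorem~\ref{exist} therefore
provides a torsion-free $\Phi_\eps$ with
$$
\sup|\Phi_\eps-\Phi|\le C\eps^{1/6}.
$$
So $g(\Phi_\eps)$ is $(1+o(1))$-bi-Lipschitz to $\eps^2\theta^2+g(\phi)$ on
$r\ge2\rho$ and to $g_N+\eps^2g_Z$ on $r\le2\rho$. The fibres of the latter region
over $N$ have diameter $O(\rho)$, which proves (a). Parts (b) and (c) follow from
Remark~\ref{regularity}. For (b) we apply it on local coverings which unwrap the
circle, where $\Phi$ and $e$ are translation-invariant. For (c) we apply it to the
rescaled structures.

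Since $0=\int_Y\delta\we\psi=\int_Nk\vol_N$, the submanifold $D$ is non-empty.
Removing $N$ from $Y$ does not change $\pi_1$, and attaching the Taub--NUT bundles
to $P$ kills the circle fibre. So the complement in $M$ of the tubes around $\Sigma$
has the orbifold fundamental group of $Y/\sigma$. By the last fact quoted before
Lemma~\ref{primitives}, each of these tubes kills precisely the conjugacy class of
the local isotropy element along that component of $\Sigma$. The quotient is
$\pi_1(Y/\sigma)$.

Suppose that $M$ is simply-connected and that the holonomy is not $\Spin(7)$ for a
sequence $\eps\to0$. Then $\Lambda^2_7$ has a parallel section of unit length. For
the product structure on $\RE\times Y$, the bundle $\Lambda^2_7$ is isomorphic to
$TY$ as a bundle with connection. By (b), a subsequence of these sections converges
to a parallel unit vector field on $Y^*$. It extends across $N$, which has
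codimension 3, so $b^1(Y)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.g2}]
As $b^1(X)=0$, every class in $H^2(X\times S^1)$ is pulled back from $X$. Its
restriction to a component of $L\times S^1$ has square zero, so is anti-self-dual
only if it vanishes. Thus (iv) holds. We take $Q$, its connection and the initial
identification $P\cong P^0$ to be pulled back from $X$. The remaining choices in
Proposition~\ref{outer} solve linear equations and can be averaged over $S^1$. Then
$M=M^7\times S^1$, and $\Phi$ and $e$ are $S^1$-invariant. By Theorem~\ref{exist} so
is $\Phi_\eps$.

The Killing field $\partial_s$ is parallel, because $M$ is compact and Ricci-flat.
Hence $|\partial_s|^{-1}\partial_s\hk\Phi_\eps$ descends to a torsion-free
$G_2$-structure on $M^7$. The remaining claims follow from Theorem~\ref{main} and
the holonomy criterion in \S\ref{synopsis}.
\end{proof}

\section{Examples of the construction}\label{examples}

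The next result produces the bundle $P$ and verifies the cohomological conditions.

\begin{prop}\label{isotopy}
Let $(Y,\phi,\sigma,D)$ satisfy Definition~\ref{config}(i). Suppose that each
component of $D_+$ is obtained from a component of $\Sigma$ by an
orientation-preserving isotopy, which has nowhere vanishing initial normal velocity
and does not meet $\Sigma$ again. Suppose that each component of $\Sigma$ is used
once or twice. Then there is a bundle $P$ making the configuration admissible, with
$k=-2$ or $k=-4$ respectively.

In particular, if $\Sigma$ is non-empty, has no isolated points and carries a nowhere
vanishing closed self-dual 2-form, then there is an admissible configuration with
$k=-4$ along $\Sigma$.
\end{prop}

\begin{proof}
Let $C_+$ be the 5-chain swept out by the isotopies and $C=C_++\sigma(C_+)$, so that
$\partial C=\sum kN$. Circle bundles over $Y^*$ with an involution as in (ii) are
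classified by $H^2(Y^*/\sigma;\ZE^-)$, where $\ZE^-$ is the local system of the
double cover. This is the orientation system of $Y^*/\sigma$. So the image of $C_+$,
a locally finite cycle, defines such a bundle $P$ by Poincar\'e duality. It has the
required degrees.

Near $\Sigma$, an isotopy with normal velocity $n$ contributes the class dual to the
section $[n]$ of the projective bundle of $\nu$. The rotation field
$x\mapsto n\times x$ on the fibres vanishes transversely along exactly this section.
Hence the contribution is the twisted Euler class of the vertical tangent bundle,
which is the class of $Q\times_GH_{-2}$. This proves (ii).

The class $c_1(P)$ is represented by the current of integration over $C$, whose
coexact part is $F/2\pi$. So (iii) holds if $\int_C\gamma=0$ for every harmonic
5-form $\gamma$. By \eqref{g2id}, $\gamma=\alpha\we\phi$ for a harmonic 2-form
$\alpha$, and
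$$
\int_C\alpha\we\phi=\int_{C_+}(\alpha-\sigma^*\alpha)\we\phi .
$$
The form $\alpha-\sigma^*\alpha$ restricts to zero on $\Sigma$, so its pull-back
under each isotopy is exact. Since $\phi$ vanishes on $\partial C_+$, the integral is
zero by Stokes' theorem. The same argument shows that $H^2(Y)^-$ restricts to zero on
$D$, which gives (iv).

For the last claim, let $\zeta$ be the given form. By McLean's theorem \cite{mclean}
there is a family of coassociative submanifolds $\Sigma_t$ with $\Sigma_0=\Sigma$ and
velocity $\zeta$. For small $t$, the submanifolds $\Sigma_t$, $\Sigma_{2t}$ and their
images under $\sigma$ are the graphs of $\pm t\zeta+O(t^2)$ and $\pm2t\zeta+O(t^2)$.
They are therefore disjoint, and we take $D_+=\Sigma_t\sqcup\Sigma_{2t}$.
\end{proof}

When $Y=X\times S^1$ the same proof can be carried out on $X$. The last hypothesis
then asks for a nowhere vanishing harmonic 1-form on the fixed set in $X$. This
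condition is studied for K3-fibred 3-folds in \cite{CPS}.

\subsection{A flat base}

On $T^6=(\CX/\ZE[i])^3$ consider the commuting involutions
$$
\sigma_0=(\bar z_1,\bar z_2,\bar z_3),\quad
\sigma_1=(\bar z_1+\tfrac i2,-\bar z_2,-\bar z_3),\quad
\sigma_2=(-\bar z_1,\bar z_2+\tfrac i2,\tfrac12-\bar z_3).
$$
Each sends $dz_{123}$ to its conjugate. The products $\sigma_a\sigma_b$ form a group
$\ZE_2^2$ acting freely, and the quotient $X$ is a flat Calabi--Yau 3-fold with
$b^1=0$. The $\sigma_a$ all induce the same involution $\sigma$ of $X$. As
$\sigma_0\sigma_1\sigma_2$ has no fixed points, the fixed set of $\sigma$ consists of
six 3-tori, two in each of three directions. The orbifold group of $X/\sigma$ is
generated by elements with fixed points, so $X/\sigma$ is simply-connected.

Let $L_+$ consist of twelve linear tori in general position, four in each direction.
Tori in different directions share a normal coordinate, so all the tori are disjoint.
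Each can be reached from either parallel fixed torus by a translation avoiding the
rest of the fixed set. Proposition~\ref{isotopy} and Theorem~\ref{main.g2} now give
metrics with holonomy $G_2$ collapsing to $X/\sigma$. They have Atiyah--Hitchin
fibres along the six fixed tori and Taub--NUT fibres along the twelve chosen ones.

\subsection{A base with holonomy $SU(3)$}\label{su3}

Let $S\subset\CX P^3$ be the quartic $z_0^4+z_1^4+z_2^4=z_3^4$. Blow up the base curve
of a general real pencil of quartics containing $S$ and remove the proper transform
of $S$. The result $V$ is simply-connected. By \cite[Theorems D and E]{HHN} it has a
Calabi--Yau structure $(\omega,\Omega)$ exponentially asymptotic to
$$
dt\we dy+\kappa_1,\qquad (dt+i\,dy)\we(\kappa_2+i\kappa_3),\qquad y\in\RE/2\pi\ZE,
$$
where $(\kappa_i)$ is a hyperk\"ahler triple on $S$. By uniqueness, we can arrange
that complex conjugation $c$ sends $(\omega,\Omega)$ to $(-\omega,-\bar\Omega)$. On
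the end, $c$ acts by $y\mapsto-y$ and by an involution $\iota$ of $S$ with
$\iota^*(\kappa_1,\kappa_2,\kappa_3)=(-\kappa_1,-\kappa_2,\kappa_3)$. The fixed set of
$\iota$ is a 2-sphere.

We shall join such pieces along a neck of length $2T$, as in \cite{tcs,DY}. Take
products with tori to reach dimension 8 and cut off exponentially decaying primitives
in the middle of the neck. This gives a closed 4-form which differs from an admissible
one by an amount exponentially small in $T$. The geometry is uniformly bounded, so
Theorem~\ref{exist} applies with $m$, $A$ and $v$ independent of $T$. The solution
keeps all symmetries of the construction and is smoothly close to the glued structure.
As in the proof of Theorem~\ref{main.g2}, it descends to the quotient by the torus.

Join $(V,\omega,\Omega)$ to $(V,-\omega,\bar\Omega)$ by the map
$(t,y,p)\mapsto(2T-t,y,\iota p)$, which matches the asymptotic forms. For large $T$ we
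obtain a simply-connected Calabi--Yau 3-fold $X$, necessarily with holonomy $SU(3)$.
Exchanging the two halves is an antiholomorphic involution $\sigma$, with fixed set
$S^1\times S^2$ in the middle of the neck. The harmonic representative of $[dy]$ on the
fixed set is close to $dy$, so it vanishes nowhere. Proposition~\ref{isotopy} and
Theorem~\ref{main.g2} give a simply-connected compact 7-manifold with holonomy $G_2$
collapsing to $X/\sigma$.

\subsection{A base with holonomy $G_2$}

Keep $V$, $c$ and $\iota$ from \S\ref{su3}. The forms
$(\kappa_1',\kappa_2',\kappa_3')=(-\kappa_3,-\kappa_2,-\kappa_1)$ are also a
hyperk\"ahler triple. For its first complex structure, $\iota$ is a non-symplectic
holomorphic involution. Following Kovalev and Lee \cite{KL}, let $V'$ be the crepant
resolution of $(S\times\CX^*)/\langle(\iota,z\mapsto1/z)\rangle$, which is
simply-connected. It has the holomorphic involution $\jmath(p,z)=(\iota p,-z)$, whose
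fixed set is the copy of $S$ over $z=\pm i$.

By \cite{HHN} again, $V'$ has a Calabi--Yau structure with
$\jmath^*(\omega',\Omega')=(\omega',-\Omega')$, asymptotic to
$$
dt'\we dx+\kappa_1',\qquad (dt'+i\,dx)\we(\kappa_2'+i\kappa_3'),\qquad z=e^{t'+ix}.
$$
With $t'=2T-t$, the $G_2$-forms $dx\we\omega+\Re\Omega$ on $V\times S^1_x$ and
$dy\we\omega'+\Re\Omega'$ on $V'\times S^1_y$ have the same limit,
$$
-dt\we dx\we dy+dt\we\kappa_2+dx\we\kappa_1-dy\we\kappa_3 .
$$
For large $T$ their twisted connected sum $Y$ is a simply-connected $G_2$-manifold,
so it has holonomy $G_2$. The involutions $(c,\,x\mapsto x+\pi)$ and
$(\jmath,\,y\mapsto-y)$ of the two halves agree on the neck and reverse these forms.
They define an involution $\sigma$ of $Y$ with $\sigma^*\phi=-\phi$.

The first involution is free, so $\Sigma$ consists of two K3 surfaces in
$V'\times\{0,\pi\}$. For the product metric, $\omega'$ restricts to a nowhere vanishing
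closed self-dual form on them. Harmonic self-dual forms vary continuously with the
metric, so such a form persists for large $T$. Since $Y/\sigma$ is simply-connected and
$b^1(Y)=0$, Proposition~\ref{isotopy} and Theorem~\ref{main} give a compact 8-manifold
with holonomy $\Spin(7)$ collapsing to $Y/\sigma$. It has Atiyah--Hitchin fibres along
two K3 surfaces and Taub--NUT fibres along four, and its Euler characteristic is
$6\cdot24=144$.

\begin{thebibliography}{HHN}

\bibitem[AH]{AH} M.F. Atiyah and N.J. Hitchin. The geometry and dynamics of magnetic
monopoles. Princeton Univ. Press, 1988.

\bibitem[CPS]{CPS} S.-K. Chiu, D. Platt and C. Spicer. Nowhere-vanishing harmonic
1-forms on real loci of K3-fibred Calabi--Yau 3-folds. arXiv:2606.31224.

\bibitem[DY]{DY} M. Doi and N. Yotsutani. Doubling construction of Calabi--Yau
threefolds. arXiv:1305.0074.

\bibitem[Fo1]{foscolo-k3} L. Foscolo. ALF gravitational instantons and collapsing
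Ricci-flat metrics on the K3 surface. {\it J. Diff. Geom.} {\bf 112} (2019), 79--120.

\bibitem[Fo2]{foscolo-spin7} L. Foscolo. Complete noncompact $\Spin(7)$ manifolds from
self-dual Einstein 4-orbifolds. {\it Geom. Topol.} {\bf 25} (2021), 339--408.

\bibitem[FHN]{FHN} L. Foscolo, M. Haskins and J. Nordstr\"om. Complete noncompact
$G_2$-manifolds from asymptotically conical Calabi--Yau 3-folds. {\it Duke Math. J.}
{\bf 170} (2021), 3323--3416.

\bibitem[GM]{GM} G.W. Gibbons and N.S. Manton. Classical and quantum dynamics of BPS
monopoles. {\it Nuclear Phys. B} {\bf 274} (1986), 183--224.

\bibitem[HHN]{HHN} M. Haskins, H.-J. Hein and J. Nordstr\"om. Asymptotically
cylindrical Calabi--Yau manifolds. {\it J. Diff. Geom.} {\bf 101} (2015), 213--265.

\bibitem[Hi]{hitchin} N.J. Hitchin. Lectures on special Lagrangian submanifolds.
arXiv:math/9907034.

\bibitem[H\"o]{hormander} L. H\"ormander. The analysis of linear partial differential
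operators III. Springer, 1985.

\bibitem[Jo]{joyce} D.D. Joyce. Compact manifolds with special holonomy. Oxford Univ.
Press, 2000.

\bibitem[JK]{JK} D.D. Joyce and S. Karigiannis. A new construction of compact
torsion-free $G_2$-manifolds by gluing families of Eguchi--Hanson spaces.
{\it J. Diff. Geom.} {\bf 117} (2021), 255--343.

\bibitem[KM]{KM} S. Kachru and J. McGreevy. M-theory on manifolds of $G_2$ holonomy and
type IIA orientifolds. {\it JHEP} 06 (2001), 027.

\bibitem[Ko1]{tcs} A. Kovalev. Twisted connected sums and special Riemannian holonomy.
{\it J. Reine Angew. Math.} {\bf 565} (2003), 125--160.

\bibitem[Ko2]{acyl} A. Kovalev. Asymptotically cylindrical manifolds with holonomy
$\Spin(7)$. I. arXiv:1309.5027.

\bibitem[KL]{KL} A. Kovalev and N.-H. Lee. K3 surfaces with non-symplectic involution
and compact irreducible $G_2$-manifolds. {\it Math. Proc. Camb. Phil. Soc.} {\bf 151}
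(2011), 193--218.

\bibitem[Ma]{majewski} V.F. Majewski. $\Spin(7)$-orbifold resolutions.
arXiv:2509.16057.

\bibitem[Mc]{mclean} R.C. McLean. Deformations of calibrated submanifolds.
{\it Comm. Anal. Geom.} {\bf 6} (1998), 705--747.

\bibitem[Pl]{platt} D. Platt. Improved estimates for $G_2$-structures on the
generalised Kummer construction. arXiv:2011.00482.

\bibitem[Se]{sen} A. Sen. A note on enhanced gauge symmetries in M- and string theory.
{\it JHEP} 09 (1997), 001.

\bibitem[SZ]{SZ} S. Sun and R. Zhang. Complex structure degenerations and collapsing of
Calabi--Yau metrics. arXiv:1906.03368.

\end{thebibliography}
\end{document}
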